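\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\closeremark}{\hfill$\triangleleft$}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\midp}{mid}
\DeclareMathOperator{\Lip}{Lip}

\title{From almost invariant sections to laws\\ in nonpositively curved groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a group act properly and cocompactly on a Busemann space, for instance a CAT(0) space. We prove that a subgroup satisfying a law is virtually abelian, and that a finitely generated subgroup is either virtually abelian or of infinite girth. These weak forms of the Tits alternative appear to be new even for CAT(0) groups. We also prove that torsion subgroups are finite and that amenable subgroups are virtually abelian, which was known in the CAT(0) case. The main tool is the barycentric averaging of Bochi and Navas.
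\end{abstract}

\section{Introduction}

\subsection{Setting and main results}

Let $(X,d)$ be a complete metric space in which any two points $x$, $y$ are joined by a unique geodesic, and let $\midp(x,y)$ be its midpoint. One calls $X$ a \emph{Busemann space} if
\begin{equation}\label{e.busemann}
d\big(\midp(x,y),\midp(x',y')\big)\le \tfrac12 d(x,x')+\tfrac12 d(y,y')
\end{equation}
for all $x,y,x',y'$. Complete CAT(0) spaces and strictly convex Banach spaces are examples.

A metric space is \emph{proper} if its closed balls are compact. An isometric action of a group $G$ on a proper space is \emph{geometric} if it is cocompact and $\{g : gB\cap B\neq\emptyset\}$ is finite for every bounded set $B$. A \emph{Busemann group} is a group with a geometric action on a Busemann space. Every CAT(0) group is one.

The Tits alternative predicts that a subgroup of such a group is either virtually abelian or contains a nonabelian free group. It is open for CAT(0) groups; see \cite[\S2]{HO} for its history. We consider three of its consequences: a subgroup that is not virtually abelian should be non-amenable, should not be a torsion group, and should not satisfy a law.

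Here a \emph{law} of a group $\Gamma$ is a nontrivial element $w$ of a free group such that $w(g_1,\dots,g_r)=1$ for all $g_1,\dots,g_r\in\Gamma$. We say that $\Gamma$ has \emph{infinite girth} if, for every $L$, it has a finite generating tuple on which no nonempty reduced word of length at most $L$ vanishes.

\begin{mainthm}[Laws and girth]\label{t.laws}
Let $\Gamma$ be a subgroup of a Busemann group.
\begin{enumerate}
\item If $\Gamma$ satisfies a law, then it is finitely generated and virtually abelian.
\item If $\Gamma$ is a torsion group, then it is finite.
\item If $\Gamma$ is finitely generated and not virtually abelian, then it has infinite girth.
\end{enumerate}
\end{mainthm}

Our result on amenability requires less of the space. A \emph{barycenter map} on a metric space $X$ assigns a point $\bary\mu\in X$ to each finitely supported probability measure $\mu$, in such a way that $\bary\delta_x=x$ and
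\begin{equation}\label{e.bar}
d\Big(\bary\sum_i\lambda_i\delta_{x_i},\ \bary\sum_i\lambda_i\delta_{y_i}\Big)\le\sum_i\lambda_i\,d(x_i,y_i).
\end{equation}
Proper Busemann spaces have barycenter maps that commute with all isometries (see \S\ref{ss.bary}).

\begin{mainthm}[Amenable subgroups]\label{t.amenable}
Let $G$ act geometrically on a proper metric space with a $G$-equivariant barycenter map. Then every amenable subgroup of $G$ is finitely generated and virtually abelian.
\end{mainthm}

\subsection{Cocycles and random words}

The non-amenable case of Theorem~\ref{t.laws} comes from a statement about cocycles. In this subsection we assume that
\begin{equation}\label{e.hyp}
\begin{gathered}
\text{$X$ is either a complete CAT(0) space, or}\\
\text{a proper Busemann space with cocompact isometry group.}
\end{gathered}
\end{equation}
Let a countable group $\Gamma$ act on $X$ by isometries, and fix $p\in X$.

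Let $T$ be an invertible ergodic measure-preserving transformation of a probability space $\Omega$. Let $A\colon\Omega\to\Gamma$ be measurable, with $\E\,d(p,Ap)<\infty$. Define $Z_n\colon\Omega\to\Gamma$ for $n\in\Z$ by
$$
Z_0=1,\qquad Z_{n+1}(\omega)=Z_n(\omega)A(T^n\omega),
$$
and put $x_n:=Z_np$. By Kingman's theorem, $d(x_0,x_n)/n$ converges almost surely and in $L^1$ to a constant $\ell$, the \emph{drift}.

\begin{mainthm}[Orbits are asymptotically straight]\label{t.straight}
Under assumption \eqref{e.hyp},
$$
\lim_{n\to\infty}\frac1n\,\E\,d\big(x_0,\midp(x_{-n},x_n)\big)=0 .
$$
\end{mainthm}

Now let $\mu$ be a symmetric probability measure whose support is finite and generates $\Gamma$. The $\mu$-random walk is a cocycle over a Bernoulli shift; let $\ell$ be its drift. An \emph{admissible word of length $k\ge1$} is an expression
$$
w=c_0t_1c_1t_2\cdots t_kc_k ,
$$
where the $c_i$ are constants in $\Gamma$, and $t_1\cdots t_k$ is a reduced word in letters $a_1^{\pm1},\dots,a_r^{\pm1}$.

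\begin{mainthm}[Random words]\label{t.words}
Assume \eqref{e.hyp}, and let $w$ be an admissible word of length $k$. Let $w_n\in\Gamma$ be obtained by substituting for $a_1,\dots,a_r$ independent random elements of law $\mu^{*n}$. Then
$$
\frac1n\,d(p,w_np)\longrightarrow k\ell\quad\text{in probability.}
$$
\end{mainthm}

Theorems~\ref{t.amenable} and~\ref{t.straight} both rest on an idea of Bochi and Navas \cite{BN}. Barycenters of long pieces of an orbit form a section whose displacement in one step is almost the drift, and a similar averaging works over F\o lner sets. For Theorem~\ref{t.straight}, this turns a question at scale $n$ into a question at bounded scale, where compactness makes the uniqueness of midpoints uniform. For Theorem~\ref{t.amenable}, we average nonexpansive maps of $X$ to obtain equivariant ones. These replace the nearest-point projections of CAT(0) geometry.

\subsection{Earlier work and applications}

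The Tits alternative is known for several classes of CAT(0) groups, including those acting geometrically on cube complexes \cite{SW} and on $2$-dimensional complexes \cite{OP}. For general CAT(0) groups, Theorem~\ref{t.amenable} is due to Adams and Ballmann \cite{AB}, and we borrow from them the use of invariant measures on horofunctions in \S\ref{ss.affine}. Outside the CAT(0) setting, the closest results that we know concern abelian and solvable subgroups \cite{DL,Va}.

Swenson \cite{Sw} asked whether a CAT(0) group can have an infinite torsion subgroup. Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW} recently showed that it cannot. Their theorem is the case of the laws $a^m$ and of CAT(0) groups in Theorem~\ref{t.laws}. The strategy of playing an algebraic hypothesis against the drift of a random walk comes from their work and from \cite{IK}. Haettel and Osajda \cite{HO} proved that torsion subgroups of Helly groups are finite. They conjectured a fixed point theorem for torsion groups in many other settings, among them complexes with a convex bicombing. The girth alternative was introduced by Akhmedov \cite{Ak}, who proved it for hyperbolic groups and linear groups.

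In uniformly convex spaces, and so in CAT(0) spaces, Theorem~\ref{t.straight} is an easy relative of the theorem of Karlsson and Margulis \cite{KM}. Its new case is the second one in \eqref{e.hyp}, where uniform convexity is not assumed.

\medskip

Theorem~\ref{t.words} does not require a proper action. It therefore extends the Adams--Ballmann alternative for amenable groups to groups with a law.

\begin{corollary}
Let a finitely generated group with a law act isometrically on a complete CAT(0) space that is proper or has finite telescopic dimension. Then it fixes a point at infinity or preserves a flat, possibly a single point.
\end{corollary}

\begin{proof}
Take $\mu$ as above. Theorem~\ref{t.words}, applied to the law, gives $\ell=0$. Izeki \cite{Iz} proved that, on these spaces, an action with $\ell=0$ and no fixed point at infinity preserves a flat.
\end{proof}

\begin{corollary}
A group $G$ as in Theorem~\ref{t.amenable} is $C^*$-simple if and only if it has no nontrivial virtually abelian normal subgroup.
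\end{corollary}

\begin{proof}
By Theorem~\ref{t.amenable}, $G$ has countably many amenable subgroups. A group with this property is $C^*$-simple if and only if its amenable radical is trivial \cite{BKKO}.
\end{proof}

\begin{remark}
Barycenters alone do not suffice for Theorem~\ref{t.words}. A finitely generated group $\Gamma$ acts on $\ell^\infty(\Gamma)$ by affine isometries, with an orbit isometric to $\Gamma$. Free Burnside groups of large odd exponent are non-amenable \cite{Ad}, so they have both a law and an action of positive drift.~\closeremark
\end{remark}

\subsection{Further questions}

We do not prove the Tits alternative. Theorem~\ref{t.words} treats finitely many words at a time, and the errors in its proof accumulate along the word. If the action is proper and $\ell>0$, do two independent random elements generate a free group with probability tending to~$1$?

We also do not know whether Theorem~\ref{t.laws} holds for all the groups of Theorem~\ref{t.amenable}. What is missing is Theorem~\ref{t.straight} for spaces whose geodesics are not unique.

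\subsection{Organization of the paper}

Section~\ref{s.prelim} collects facts about barycenters and geometric actions. Theorems~\ref{t.straight} and~\ref{t.words} are proved in Section~\ref{s.cocycles}. Theorem~\ref{t.amenable} is proved in Section~\ref{s.amenable}, which is independent of Section~\ref{s.cocycles}. In Section~\ref{s.laws} we deduce Theorem~\ref{t.laws}.

\section{Preliminaries}\label{s.prelim}

\subsection{Barycenter maps}\label{ss.bary}

Inequality \eqref{e.bar} says that $\bary$ is $1$-Lipschitz for the $1$-Wasserstein metric. We use the following existence result.

\begin{theorem}[\cite{EH,Na,St}]
Every separable Busemann space, and every complete CAT(0) space, has a barycenter map that is equivariant under all isometries.
\end{theorem}

More generally, a complete space with an equivariant reversible conical bicombing has an equivariant barycenter map \cite{De,Ba}. So Theorem~\ref{t.amenable} covers geometric actions that preserve such a bicombing.

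We write $\bary(z_1,\dots,z_N)$ for the barycenter of $\frac1N\sum\delta_{z_i}$. Matching equal points in \eqref{e.bar} gives the estimate on which \cite{BN} is based:
\begin{equation}\label{e.telescope}
d\big(\bary(z_0,\dots,z_{N-1}),\ \bary(z_1,\dots,z_N)\big)\le\frac1N\,d(z_0,z_N).
\end{equation}

\subsection{Geometric actions}

For an isometry $g$, let $\tau(g):=\lim_n d(p,g^np)/n$. The next lemma is standard for CAT(0) groups \cite{BH}.

\begin{lemma}\label{l.geometric}
Let $G$ act on $X$ as in Theorem~\ref{t.amenable}.
\begin{enumerate}
\item The finite subgroups of $G$ have bounded order.
\item There is $\tau_0>0$ such that $\tau(g)\ge\tau_0$ for every $g\in G$ of infinite order.
\item Let $S\subset G$ be finite, with centralizer $C$, and let $r\ge0$. Then the set $\{x : d(x,sx)\le r\text{ for all }s\in S\}$ is covered by the $C$-translates of a compact set.
\end{enumerate}
\end{lemma}

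\begin{proof}
Let $K$ be compact with $GK=X$. The set $\Sigma$ of elements that move some point of $K$ by at most $1$ is finite.

(1) A finite subgroup fixes the barycenter of an orbit, so it is conjugate to a subset of $\Sigma$.

(2) Elements of infinite order have no fixed point. Hence there is $\tau_0\in(0,1]$ such that those in $\Sigma$ move every point of $K$ by at least $\tau_0$. By conjugation, every $g$ of infinite order moves every point of $X$ by at least $\tau_0$. On the other hand, by \eqref{e.telescope}, $g$ moves $\bary(p,gp,\dots,g^{N-1}p)$ by at most $d(p,g^Np)/N$.

(3) Suppose that a point $x$ of the given set lies in $gK$. Then the tuple $(g^{-1}sg)_{s\in S}$ belongs to a finite set independent of $x$. Choose $g_1,\dots,g_m$ realizing the tuples that occur. Then $gg_j^{-1}\in C$ for some $j$, and so $x\in Cg_jK$.
\end{proof}

\section{Cocycles and random words}\label{s.cocycles}

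Throughout this section we assume \eqref{e.hyp}.

\subsection{Approximate midpoints}

\begin{lemma}\label{l.midpoints}
For all $\ell\ge0$ and $\delta>0$ there is $\epsilon>0$ with the following property. If $d(a,b)\ge\ell-\epsilon$, and each of $c$, $c'$ is within $\ell/2+\epsilon$ of both $a$ and $b$, then $d(c,c')\le\delta$.
\end{lemma}

\begin{proof}
In a CAT(0) space, use the inequality
$$
d(c,\midp(a,b))^2\le\tfrac12d(a,c)^2+\tfrac12d(b,c)^2-\tfrac14d(a,b)^2 .
$$
In the other case, suppose that there are counterexamples with $\epsilon\to0$. Move them into a compact set by isometries and take a limit. This gives two distinct midpoints of one pair of points, contradicting the uniqueness of geodesics.
\end{proof}

\subsection{Straightening an orbit: proof of Theorem~\ref{t.straight}}

Fix $\delta>0$. Let $\epsilon$ be given by Lemma~\ref{l.midpoints}, with $\ell$ the drift. For an integer $N$ to be chosen, define
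$$
y_i:=\bary(x_i,\dots,x_{i+N-1}),\qquad L_i:=\tfrac1N\,d(x_i,x_{i+N}),\qquad m_{i,j}:=\midp(y_i,y_j).
$$
These random points take countably many values, and their distances to $p$ are integrable. We have $x_{i+k}(\omega)=Z_k(\omega)\,x_i(T^k\omega)$. By equivariance, the law of the distance between any two of our points is unchanged when all indices are shifted by the same integer.

By \eqref{e.telescope}, $d(y_i,y_{i+1})\le L_i$. By Kingman's theorem,
$$
\epsilon_N:=\E|L_i-\ell|\longrightarrow0\quad\text{as }N\to\infty.
$$

Fix $i,j\in\Z$, and consider the quadrilateral with vertices
$$
a=m_{i,j},\qquad c=m_{i+1,j},\qquad b=m_{i+1,j+1},\qquad c'=m_{i,j+1}.
$$
Its sides are bounded using \eqref{e.busemann}:
\begin{equation}\label{e.sides}
d(a,c),\ d(c',b)\le L_i/2,\qquad d(a,c'),\ d(c,b)\le L_j/2 .
\end{equation}
Its diagonal $ab$ is on average at least the drift. Indeed, by shift invariance and the triangle inequality,
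$$
k\,\E\,d(a,b)\ge\E\,d(m_{i,j},m_{i+k,j+k})\ge\E\,d(x_0,x_k)-2\,\E\,d(x_0,m_{i,j}),
$$
and letting $k\to\infty$ gives $\E\,d(a,b)\ge\ell$.

Put
$$
\Delta:=|L_i-\ell|+|L_j-\ell|+\Big(\frac{L_i+L_j}2-d(a,b)\Big).
$$
The last term is nonnegative by \eqref{e.sides}, and its expectation is at most $\epsilon_N$. Thus $\E\Delta\le3\epsilon_N$. Moreover, $d(a,b)\ge\ell-\Delta$, and the four sides have length at most $\ell/2+\Delta$.

If $\Delta\le\epsilon$, then $d(c,c')\le\delta$ by Lemma~\ref{l.midpoints}. Otherwise, $d(c,c')\le\ell+2\Delta\le(\ell/\epsilon+2)\Delta$. Choose $N$ so large that $3(\ell/\epsilon+2)\epsilon_N\le\delta$. Then
$$
\E\,d(m_{i+1,j},m_{i,j+1})\le2\delta\qquad\text{for all }i,j\in\Z .
$$
Summing over $(i,j)=(-k-1,k)$ for $0\le k<n$, and using $m_{0,0}=y_0$, we obtain
$$
\E\,d\big(y_0,\midp(y_{-n},y_n)\big)\le2\delta n .
$$
Finally, $\E\,d(x_i,y_i)$ is a finite constant $C_N$ independent of $i$. By \eqref{e.busemann},
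$$
\E\,d\big(x_0,\midp(x_{-n},x_n)\big)\le2\delta n+2C_N .
$$
Since $\delta$ was arbitrary, the theorem follows.\qed

\subsection{Following a word: proof of Theorem~\ref{t.words}}

In this subsection, $o(n)$ denotes a random variable whose quotient by $n$ tends to $0$ in probability. A \emph{half-block} is a random element of law $\mu^{*\lfloor n/2\rfloor}$ or $\mu^{*\lceil n/2\rceil}$. Since $\mu$ is symmetric, the inverse of a half-block is a half-block.

\begin{lemma}\label{l.corner}
Fix $c\in\Gamma$. If $u$, $v$ are independent half-blocks, then
$$
d\big(p,\midp(u^{-1}p,\,cvp)\big)=o(n).
$$
\end{lemma}

\begin{proof}
Let $u$ and $v$ have laws $\mu^{*i}$ and $\mu^{*j}$. Choose $q\ge0$ with $\mu^{*q}(c)>0$. For the two-sided random walk we have
$$
d\big(x_0,\midp(x_{-i},x_{q+j})\big)=o(n).
$$
This follows from Theorem~\ref{t.straight} and \eqref{e.busemann}, because the steps are bounded and $i$, $q+j$ differ from $\lfloor n/2\rfloor$ by bounded amounts. The estimate persists after conditioning on the fixed event $\{Z_q=c\}$, which has positive probability. Under this conditioning, $(x_{-i},x_{q+j})$ has the law of $(u^{-1}p,cvp)$.
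\end{proof}

Write each of the $r$ random elements as a product of two half-blocks, all $2r$ of them independent. Then
$$
w_n=e_1u_1e_2u_2\cdots e_{2k}u_{2k}e_{2k+1},
$$
where the $e_i$ are constants and each $u_i$ is one of these half-blocks or its inverse. The same half-block may occur many times. However, \emph{two consecutive ones are always independent}: they could come from the same half-block only if $t_{j+1}=t_j^{-1}$ for some $j$.

Let $W_i:=e_1u_1\cdots e_iu_i$ and $q_i:=W_ip$, with $q_0=p$. For $1\le i<2k$, the isometry $W_i^{-1}$ sends $(q_{i-1},q_i,q_{i+1})$ to
$$
(u_i^{-1}e_i^{-1}p,\ p,\ e_{i+1}u_{i+1}p).
$$
The first of these points is at a constant distance from $u_i^{-1}p$. Lemma~\ref{l.corner} therefore gives
$$
d\big(q_i,\midp(q_{i-1},q_{i+1})\big)=o(n).
$$
Put $f_i:=d(p,q_i)$. By \eqref{e.busemann}, $2f_i\le f_{i-1}+f_{i+1}+o(n)$, that is,
$$
f_{i+1}-f_i\ge f_i-f_{i-1}-o(n).
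$$
Since $f_1-f_0=\ell n/2+o(n)$, each of the $2k$ increments is at least $\ell n/2-o(n)$. Each is also at most $d(q_i,q_{i+1})=\ell n/2+o(n)$. Hence $f_{2k}=k\ell n+o(n)$. As $w_np$ is at a constant distance from $q_{2k}$, the proof is complete.\qed

\section{Amenable subgroups}\label{s.amenable}

Let $G$ act on $X$ as in Theorem~\ref{t.amenable}, and fix $p\in X$. Until the last step, $\Gamma\le G$ is a \emph{finitely generated} amenable subgroup. Let $C$ be its centralizer in $G$. Let $(F_N)$ be a F\o lner sequence, so that $|sF_N\triangle F_N|/|F_N|\to0$ for every $s\in\Gamma$.

\subsection{Convex functions}

Convexity will always refer to the barycenter map. A set is \emph{convex} if it contains the barycenter of each finitely supported probability measure $\mu$ on it. A function $f$ on such a set is \emph{convex} if $f(\bary\mu)\le\int f\,d\mu$ for all these $\mu$, and \emph{affine} if equality always holds.

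By \eqref{e.bar}, the distance to a nonempty convex set, and in particular to a point, is a convex function. Convexity of functions is preserved by sums, averages, pointwise limits, and composition with elements of $G$.

\begin{lemma}[Pushing toward distant points]\label{l.push}
Let $q_n\in X$ and $1\le R_n\to\infty$, with $L:=\limsup d(p,q_n)/R_n<\infty$. A subsequence of the maps
$$
\Phi_n(x):=\bary\Big(\big(1-\tfrac1{R_n}\big)\delta_x+\tfrac1{R_n}\delta_{q_n}\Big)
$$
converges pointwise to a $1$-Lipschitz map $\Phi$ with $d(x,\Phi x)\le L$ for all $x$. If convex functions $f_n$ with a common Lipschitz constant converge pointwise to $f$, then
$$
f\circ\Phi\le f+\limsup_n f_n(q_n)/R_n .
$$
\end{lemma}

\begin{proof}
By \eqref{e.bar}, $\Phi_n$ is $1$-Lipschitz and $d(x,\Phi_nx)\le d(x,q_n)/R_n$. So the Arzel\`a--Ascoli theorem applies. For the last assertion, pass to the limit in
$f_n(\Phi_nx)\le(1-1/R_n)f_n(x)+f_n(q_n)/R_n$.
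\end{proof}

Let $\mathcal E$ be the set of convex Lipschitz functions $h\colon X\to\R$ such that, for each $g\in\Gamma$, the difference
$$
\chi_h(g):=h(gx)-h(x)
$$
does not depend on $x$. It is a convex cone, and $h\circ z\in\mathcal E$ whenever $h\in\mathcal E$ and $z\in C$.

Each $\chi_h$ is a homomorphism $\Gamma\to\R$. We regard it as a linear form on the finite-dimensional space $V:=H_1(\Gamma,\R)$, on which we fix a norm. Write $[g]\in V$ for the class of $g$. By rounding coordinates in a basis of classes, we find a constant $L_0$ and, for each $v\in V$, an element $g_v\in\Gamma$ with
\begin{equation}\label{e.round}
\|[g_v]-v\|\le L_0,\qquad d(p,g_vp)\le L_0(\|v\|+1).
\end{equation}

\subsection{Averaging a nonexpansive map}

The next proposition is the main step. It says that if no function of $\mathcal E$ increases linearly along a sequence of points, then none decreases linearly.

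\begin{proposition}\label{p.key}
Let $q_n$, $R_n$ be as in Lemma~\ref{l.push}, and suppose that
$$
\limsup_n h(q_n)/R_n\le0\qquad\text{for all }h\in\mathcal E .
$$
Let $u_n$ be convex functions with a common Lipschitz constant, converging pointwise to some $u\in\mathcal E$. Then $\limsup_n u_n(q_n)/R_n\ge0$.
\end{proposition}

\begin{proof}
Suppose that this upper limit is at most $-c<0$. Let $\mathcal M$ be the set of $1$-Lipschitz maps $\Phi\colon X\to X$ that move every point by at most $L$ and satisfy
$$
u\circ\Phi\le u-c,\qquad h\circ\Phi\le h\quad\text{for all }h\in\mathcal E .
$$
By Lemma~\ref{l.push}, $\mathcal M$ is nonempty. It is compact for locally uniform convergence, invariant under conjugation by $\Gamma$, and closed under pointwise barycenters.

\smallskip
\emph{Step 1: an equivariant map.} Take $\Phi\in\mathcal M$ and put
$$
\Psi_N(x):=\bary\big(g\Phi g^{-1}x : g\in F_N\big).
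$$
For $s\in\Gamma$, the map $s\Psi_Ns^{-1}$ is the same average taken over $sF_N$. All the points being averaged lie within $L$ of $x$. So \eqref{e.bar} gives
$$
d(s\Psi_Ns^{-1}x,\Psi_Nx)\le L\,\frac{|sF_N\triangle F_N|}{|F_N|}.
$$
Hence a subsequence of $(\Psi_N)$ converges to a map $\Psi\in\mathcal M$ that commutes with $\Gamma$.

Let $p_k:=\Psi^kp$. We have $u(p_k)\le u(p)-ck$, and $u$ is Lipschitz. So there is $c'>0$ such that
\begin{equation}\label{e.escape}
d(p,p_k)\ge2c'k\qquad\text{for all }k\ge0 .
\end{equation}
Also $d(p_k,sp_k)=d(\Psi^kp,\Psi^ksp)\le d(p,sp)$ for all $s\in\Gamma$. By Lemma~\ref{l.geometric}(3), every $p_k$ can be moved into a fixed compact set by an element of $C$.

\smallskip
\emph{Step 2: a function of $\mathcal E$ that increases under $\Psi$.} Consider the convex $1$-Lipschitz function
$$
f_N:=\frac1{|F_N|}\sum_{g\in F_N}d(\cdot,gp).
$$
It differs from $d(\cdot,p)$ by a bounded function. By \eqref{e.escape}, there is $k_N$ with
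$$
f_N(p_{k_N+1})-f_N(p_{k_N})\ge c'.
$$
Choose $z_N\in C$ so that the sequence $a_N:=z_N^{-1}p_{k_N}$ is bounded. Then $b_N:=z_N^{-1}p_{k_N+1}$ is bounded too. Put $h_N:=f_N\circ z_N-f_N(p_{k_N})$. Along a subsequence, $a_N\to a$, $b_N\to b$, and $h_N$ converges locally uniformly to a convex $1$-Lipschitz function $h$. It satisfies
\begin{equation}\label{e.increase}
h(b)-h(a)\ge c' .
\end{equation}

For $s\in\Gamma$, the function $f_N\circ s^{-1}-f_N$ has Lipschitz constant at most $|sF_N\triangle F_N|/|F_N|$. The same holds for $h_N\circ s^{-1}-h_N$, because $z_N$ commutes with $s$. Therefore $h\circ s^{-1}-h$ is constant, that is, $h\in\mathcal E$.

It follows that $h\circ z_N^{-1}\in\mathcal E$ for every $N$. Since $\Psi\in\mathcal M$,
$$
h(b_N)=h(z_N^{-1}\Psi p_{k_N})\le h(z_N^{-1}p_{k_N})=h(a_N).
$$
In the limit this contradicts \eqref{e.increase}.
\end{proof}

\subsection{A minimal invariant convex set}

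\begin{lemma}\label{l.linear}
The set $\mathcal K:=\{\chi_h:h\in\mathcal E\}$ is a linear subspace of $V^*$.
\end{lemma}

\begin{proof}
It is a convex cone containing $0$. If it is not a subspace, then $0$ is not in its relative interior. So there is $v\in V$ such that $\chi_h(v)\le0$ for all $h\in\mathcal E$, and $\chi_u(v)<0$ for some $u\in\mathcal E$. Take $q_n:=g_{nv}p$ and $R_n:=n$. By \eqref{e.round}, $d(p,q_n)=O(n)$ and $h(q_n)/n\to\chi_h(v)$ for all $h\in\mathcal E$. This contradicts Proposition~\ref{p.key} with $u_n=u$.
\end{proof}

\begin{lemma}\label{l.minimal}
There is a nonempty closed convex $\Gamma$-invariant set $Y\subset X$ on which every $h\in\mathcal E$ is affine.
\end{lemma}

\begin{proof}
Let $Y_0$ be the set of $y\in X$ for which some $v\in V$ satisfies
\begin{equation}\label{e.Y0}
h(y)\le h(p)+\chi_h(v)\qquad\text{for all }h\in\mathcal E .
\end{equation}
This set contains $p$, and it is convex and $\Gamma$-invariant.

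We can always take $v$ in a fixed complement of the annihilator of $\mathcal K$. Inequality \eqref{e.Y0} gives $-\chi_h(v)\le\Lip(h)\,d(p,y)$. By Lemma~\ref{l.linear}, we may apply this to finitely many $h$ whose characters are the elements of a basis of $\mathcal K$ and their negatives. We get $\|v\|\le L_1d(p,y)$ for a constant $L_1$. In particular, $Y_0$ is closed.

We claim that all nonempty closed convex invariant subsets of $Y_0$ meet one closed ball. Otherwise there are such subsets $Y_n$ with $R_n:=d(p,Y_n)\to\infty$. Let $y_n\in Y_n$ be nearest to $p$, and let $v_n$ satisfy \eqref{e.Y0} for $y_n$, with $\|v_n\|\le L_1R_n$. Put $q_n:=g_{-v_n}y_n\in Y_n$. By \eqref{e.round}, we have $d(p,q_n)=O(R_n)$ and
$$
h(q_n)\le h(p)+\chi_h\big(v_n+[g_{-v_n}]\big)\le h(p)+L_0\|\chi_h\|\qquad\text{for all }h\in\mathcal E .
$$
The functions $u_n:=d(\cdot,Y_n)-R_n$ are convex, $1$-Lipschitz and $\Gamma$-invariant, and they vanish at $p$. So a subsequence converges to an element of $\mathcal E$. But $u_n(q_n)=-R_n$, which contradicts Proposition~\ref{p.key}. This proves the claim.

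By the claim, properness and Zorn's lemma, there is a minimal nonempty closed convex invariant set $Y\subset Y_0$. Let $h\in\mathcal E$. Lemma~\ref{l.linear} provides $h'\in\mathcal E$ with $\chi_{h'}=-\chi_h$. The sublevel sets of $h+h'$ are closed, convex and invariant, so $h+h'$ is constant on $Y$. Thus both $h$ and $-h$ are convex on $Y$.
\end{proof}

\subsection{Affine functions separate distant points}\label{ss.affine}

Fix $Y$ as in Lemma~\ref{l.minimal} and a point $o\in Y$. For $x,y\in Y$, let
$$
\rho(x,y):=\sup\big\{|f(x)-f(y)| : f\colon Y\to\R\text{ is affine and $1$-Lipschitz}\big\}.
$$
This is a $\Gamma$-invariant pseudometric, and $\rho\le d$.

\begin{lemma}\label{l.separate}
There is $R_0\ge1$ such that $\rho(o,y)\ge\frac12d(o,y)$ for all $y\in Y$ with $d(o,y)\ge R_0$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the set of convex $1$-Lipschitz functions $\eta\colon X\to\R$ that vanish at $o$ and have the following property: for every $y\in Y$ there is $y'\in Y$ with
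$$
d(y,y')\le1,\qquad\rho(y,y')\le\tfrac12,\qquad\eta(y')\le\eta(y)-1 .
$$
By the definition of $\rho$, no element of $\mathcal H$ is affine on $Y$. Since $X$ is proper, $\mathcal H$ is compact for locally uniform convergence. The group $\Gamma$ acts on it by the homeomorphisms $\eta\mapsto\eta\circ g^{-1}-\eta(g^{-1}o)$.

Suppose that the lemma fails. Then there are $q_n\in Y$ with $R_n:=d(o,q_n)\to\infty$ and $\rho(o,q_n)<R_n/2$. Passing to a subsequence, assume that $d(\cdot,q_n)-R_n$ converges to a function $\eta$. Lemma~\ref{l.push}, with $L=1$, gives a map $\Phi$ such that $\Phi(Y)\subset Y$ and $\eta\circ\Phi\le\eta-1$. For $y\in Y$ we have $\rho(y,\Phi_ny)=\rho(y,q_n)/R_n$, and so $\rho(y,\Phi y)\le\frac12$. Hence $\eta\in\mathcal H$, and $\mathcal H$ is nonempty.

By amenability, $\mathcal H$ carries an invariant probability measure $\nu$. The function $h:=\int\eta\,d\nu(\eta)$ is convex and $1$-Lipschitz, and invariance gives $h\circ g^{-1}-h(g^{-1}o)=h$. Thus $h\in\mathcal E$, and $h$ is affine on $Y$.

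For each finitely supported probability measure $\mu$ on $Y$, the function
$$
\eta\longmapsto\int\eta\,d\mu-\eta(\bary\mu)
$$
is continuous and nonnegative on $\mathcal H$, and its $\nu$-integral is zero. It therefore vanishes on the support of $\nu$. So every element of that support is affine on $Y$, a contradiction.
\end{proof}

\subsection{Growth and finite generation: proof of Theorem~\ref{t.amenable}}

\emph{Finitely generated subgroups.} Since $X$ is proper and cocompact, there is $M$ such that a closed ball of radius $2$ contains at most $M$ points at mutual distance at least $\frac12$. This number depends only on $X$.

Let $R\ge R_0$. The map
$$
\theta(y):=\bary\Big(\big(1-\tfrac1R\big)\delta_o+\tfrac1R\delta_y\Big)
$$
sends the closed ball $B(o,2R)$ into $B(o,2)$. Suppose that $y,y'\in\Gamma o$ and $d(y,y')\ge R$. By Lemma~\ref{l.separate} and the invariance of $\rho$,
$$
d(\theta y,\theta y')\ge\rho(\theta y,\theta y')=\rho(y,y')/R\ge\tfrac12 .
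$$
Hence $\Gamma o\cap B(o,2R)$ is covered by $M$ balls of radius $R$ centered in $\Gamma o$. The counting function $n(R):=\#\{g\in\Gamma:d(o,go)\le R\}$ therefore satisfies
$$
n(2R)\le M\,n(R)\qquad\text{for all }R\ge R_0 .
$$
Since $d(o,go)$ is at most a constant times the word length of $g$, the group $\Gamma$ has polynomial growth of degree at most $\log_2M$.

By Gromov's theorem \cite{Gr}, a finitely generated group of polynomial growth has a torsion-free nilpotent subgroup of finite index. If this subgroup were not abelian, it would contain $z\ne1$ such that $z^n$ has word length $o(n)$. Then $\tau(z)=0$, contrary to Lemma~\ref{l.geometric}(2). So $\Gamma$ is virtually $\Z^k$, with $k\le\log_2M$.

\smallskip
\emph{Arbitrary subgroups.} Suppose that an amenable subgroup of $G$ is not finitely generated. Then it contains a strictly increasing chain $\Gamma_1<\Gamma_2<\cdots$ of finitely generated groups. These are virtually abelian of bounded rank. After discarding finitely many, we may assume that they are all virtually $\Z^k$ for the same $k$. The indices $[\Gamma_i:\Gamma_1]$ are then finite and tend to infinity.

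Let $C_i\le\Gamma_i$ consist of the elements with finite conjugacy class. Then $C_i\subset C_{i+1}$. The group $C_i$ is the centralizer of any normal subgroup $\Z^k$ of finite index in $\Gamma_i$. So $\Gamma_i/C_i$ is a finite subgroup of $\mathrm{GL}(k,\Z)$, and its order is bounded in terms of $k$. It follows that $[C_i:C_1]\to\infty$.

The center of $C_i$ has finite index, so its commutator subgroup is finite by Schur's theorem. Hence its torsion elements form a finite normal subgroup $T_i$, with $C_i/T_i\cong\Z^k$. By Lemma~\ref{l.geometric}(1), after discarding more terms, $T_i=T$ is independent of $i$.

The groups $A_i:=C_i/T$ are now lattices in $A_1\otimes\R$ with $[A_i:A_1]\to\infty$. Thus $k\ge1$, and Minkowski's convex body theorem gives nonzero elements $\alpha_i\in A_i$ tending to $0$.

For $g,g'\in C_i$ we have $(gg')^n\in g^ng'^nT$. So $\tau$ descends to a subadditive function on $\bigcup A_i$, with $\tau(m\alpha)=|m|\,\tau(\alpha)$ for $m\in\Z$. On $A_1$ it is bounded by a constant times the norm. Every element of $A_i$ has a nonzero multiple in $A_1$, so the same bound holds on $A_i$. Thus $\tau(\alpha_i)\to0$, contradicting Lemma~\ref{l.geometric}(2).\qed

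\section{Laws and girth}\label{s.laws}

Let $G$ act geometrically on a Busemann space $X$. Then both Theorem~\ref{t.amenable} and Theorem~\ref{t.words} apply.

\subsection{Random words are nontrivial}

\begin{lemma}\label{l.nontrivial}
Let $\Gamma\le G$ be finitely generated and not virtually abelian, and let $\mu$ be as in Theorem~\ref{t.words}. For every admissible word $w$, the probability that $w_n=1$ tends to $0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{t.amenable}, $\Gamma$ is not amenable. By Kesten's theorem \cite{Ke}, convolution by $\mu$ has norm $\lambda<1$ on $\ell^2(\Gamma)$, so $\mu^{*n}(g)\le\lambda^n$ for all $g$. By the \v Svarc--Milnor lemma \cite{BH}, the number of $g\in G$ with $d(p,gp)\le R$ grows at most exponentially in $R$. Hence, for small $\epsilon>0$, the probability that $d(x_0,x_n)\le\epsilon n$ tends to $0$. So $\ell>0$, and Theorem~\ref{t.words} gives the result.
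\end{proof}

\subsection{Proof of Theorem~\ref{t.laws}}

(1) A law is an admissible word with trivial constants. By Lemma~\ref{l.nontrivial}, every finitely generated subgroup of $\Gamma$ is virtually abelian. So $\Gamma$ is amenable, and Theorem~\ref{t.amenable} applies.

\smallskip
(2) By Lemma~\ref{l.geometric}(1), a torsion subgroup has finite exponent, and so satisfies a law. By (1), it is a finitely generated virtually abelian torsion group, hence finite.

\smallskip
(3) We use the familiar device of surrounding the generators by high powers; compare \cite{Ak}. Let $s_1,\dots,s_m$ generate $\Gamma$, and fix $L\ge1$. With $a$, $b$ two letters, put
$$
M_i:=2iL,\qquad\sigma_i:=a^{M_i}s_i\,b^{M_i}\qquad(1\le i\le m).
$$
Whatever values in $\Gamma$ we give to $a$ and $b$, the tuple $(a,b,\sigma_1,\dots,\sigma_m)$ generates $\Gamma$.

Let $W$ be a nonempty reduced word of length at most $L$ in these $m+2$ symbols. Expand each $\sigma_i^{\pm1}$, and freely reduce the subwords in $a$, $b$ delimited by the constants $s_i^{\pm1}$. We claim that the result is an admissible word. This is clear if no $\sigma_i$ occurs.

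Otherwise, the subword between two consecutive constants has one of the forms
$$
b^{M_i}u\,a^{M_j},\qquad a^{-M_i}u\,b^{-M_j},\qquad b^{M_i}u\,b^{-M_j},\qquad a^{-M_i}u\,a^{M_j},
$$
where $u$ is a reduced word in $a$, $b$ of length at most $L$. Call its two outer letters $x$ and $y$, ignoring signs. If $x\ne y$, or if $u$ is not a power of $x$, then neither outer power cancels completely. If $x=y$ and $u=x^e$, the subword equals $x^{\pm(M_i-M_j)+e}$. This is trivial only when $i=j$ and $e=0$, which is excluded because $W$ is reduced.

In all cases the reduced subword is nonempty, begins with $x^{\pm1}$, and ends with $y^{\pm1}$. Similarly, the power preceding the first constant and the power following the last one do not cancel completely. So each constant lies between a letter $a^{\pm1}$ and a letter $b^{\pm1}$, in some order. This proves the claim.

There are finitely many words $W$. By Lemma~\ref{l.nontrivial}, some values of $a$ and $b$ in $\Gamma$ make all of them nontrivial. Since $L$ was arbitrary, $\Gamma$ has infinite girth.\qed

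\begin{small}
\begin{thebibliography}{HIJKW}

\bibitem[AB]{AB} S.~Adams, W.~Ballmann. Amenable isometry groups of Hadamard spaces. \emph{Math. Ann.} 312 (1998), 183--195.

\bibitem[Ad]{Ad} S.~I.~Adian. Random walks on free periodic groups. \emph{Math. USSR Izv.} 21 (1983), 425--434.

\bibitem[Ak]{Ak} A.~Akhmedov. The girth of groups satisfying Tits alternative. \emph{J. Algebra} 287 (2005), 275--282.

\bibitem[Ba]{Ba} G.~Basso. Fixed point theorems for metric spaces with a conical geodesic bicombing. \emph{Ergodic Theory Dynam. Systems} 38 (2018), 1642--1657.

\bibitem[BN]{BN} J.~Bochi, A.~Navas. A geometric path from zero Lyapunov exponents to rotation cocycles. \emph{Ergodic Theory Dynam. Systems} 35 (2015), 374--402.

\bibitem[BKKO]{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy, N.~Ozawa. $C^*$-simplicity and the unique trace property for discrete groups. \emph{Publ. Math. IH\'ES} 126 (2017), 35--71.

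\bibitem[BH]{BH} M.~Bridson, A.~Haefliger. \emph{Metric spaces of non-positive curvature.} Springer, 1999.

\bibitem[De]{De} D.~Descombes. Asymptotic rank of spaces with bicombings. \emph{Math. Z.} 284 (2016), 947--960.

\bibitem[DL]{DL} D.~Descombes, U.~Lang. Flats in spaces with convex geodesic bicombings. \emph{Anal. Geom. Metr. Spaces} 4 (2016), 68--84.

\bibitem[EH]{EH} A.~Es-Sahib, H.~Heinich. Barycentre canonique pour un espace m\'etrique \`a courbure n\'egative. \emph{S\'eminaire de Probabilit\'es XXXIII}, Lecture Notes in Math. 1709, Springer, 1999.

\bibitem[Gr]{Gr} M.~Gromov. Groups of polynomial growth and expanding maps. \emph{Publ. Math. IH\'ES} 53 (1981), 53--73.

\bibitem[HO]{HO} T.~Haettel, D.~Osajda. Locally elliptic actions, torsion groups, and nonpositively curved spaces. arXiv:2110.12431.

\bibitem[HIJKW]{HIJKW} J.~Hou, H.~Izeki, R.~Ji, A.~Karlsson, Y.~Wu. Torsion subgroups and fixed-point rigidity in CAT(0) geometry. arXiv:2603.26158.

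\bibitem[Iz]{Iz} H.~Izeki. Isometric group actions with vanishing rate of escape on CAT(0) spaces. \emph{Geom. Funct. Anal.} 33 (2023), 170--244.

\bibitem[IK]{IK} H.~Izeki, A.~Karlsson. Torsion groups of subexponential growth cannot act on finite-dimensional CAT(0)-spaces without a fixed point. Preprint, 2024.

\bibitem[KM]{KM} A.~Karlsson, G.~Margulis. A multiplicative ergodic theorem and nonpositively curved spaces. \emph{Comm. Math. Phys.} 208 (1999), 107--123.

\bibitem[Ke]{Ke} H.~Kesten. Full Banach mean values on countable groups. \emph{Math. Scand.} 7 (1959), 146--156.

\bibitem[Na]{Na} A.~Navas. An $L^1$ ergodic theorem with values in a non-positively curved space via a canonical barycenter map. \emph{Ergodic Theory Dynam. Systems} 33 (2013), 609--623.

\bibitem[OP]{OP} D.~Osajda, P.~Przytycki. Tits alternative for $2$-dimensional CAT(0) complexes. \emph{Forum Math. Pi} 10 (2022).

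\bibitem[SW]{SW} M.~Sageev, D.~Wise. The Tits alternative for CAT(0) cubical complexes. \emph{Bull. London Math. Soc.} 37 (2005), 706--710.

\bibitem[St]{St} K.-T.~Sturm. Probability measures on metric spaces of nonpositive curvature. \emph{Contemp. Math.} 338 (2003), 357--390.

\bibitem[Sw]{Sw} E.~Swenson. A cut point theorem for CAT(0) groups. \emph{J. Differential Geom.} 53 (1999), 327--358.

\bibitem[Va]{Va} M.~Valiunas. Abelian subgroups of Helly groups. arXiv:2210.11148.

\end{thebibliography}
\end{small}

\end{document}
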